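\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{geometry,amsmath,amsthm,amssymb}
\usepackage[colorlinks,linkcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cP}{\mathcal P}
\newcommand{\fH}{\mathfrak H}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\title{\textbf{Soliton resolution for the intermediate nonlinear Schr\"odinger equation}}
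\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the intermediate nonlinear Schr\"odinger equation (INLS) of finite depth $h$,
\[
i\partial_tu+\partial_x^2u\pm2u\,\frac{D}{1-e^{-2hD}}\bigl(|u|^2\bigr)=0,\qquad (t,x)\in\R\times\R .
\]
We prove soliton resolution for every solution that stays bounded in $H^1(\R)$, with no decay assumption and no condition on the spectrum of the Lax operator. This covers all $H^1$ data in the defocusing case and all $H^1$ data of mass below $2\pi$ in the focusing case. The solution converges uniformly to a sum of solitons and breathers. In $L^2$ the remainder is a modified free wave, plus a term that tends to zero exactly when the transmission coefficient has no singular inner factor. The main tool is an exact reduction of the nonlocal spectral problem to $2\times2$ transfer matrices.
\end{abstract}

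\tableofcontents

\section{Introduction}
Solutions of a nonlinear dispersive equation are expected to separate, as time grows, into localized waves and a remainder that spreads out. When the equation has a differential Lax operator, Riemann--Hilbert analysis confirms this picture for decaying data with generic spectrum. For nonlocal Lax operators, much of the recent progress rests on explicit formulae for the flow, and these were found for models of infinitely deep water. Models of finite depth lie between the two theories.

We consider the intermediate nonlinear Schr\"odinger equation
\begin{equation}\label{inls}
i\partial_tu+\partial_x^2u+2\sigma u\,m_h(D)\bigl(|u|^2\bigr)=0,\qquad m_h(\xi)=\frac{\xi}{1-e^{-2h\xi}},\quad D=-i\partial_x .
\end{equation}
Here $0<h<\infty$ is the depth, $\sigma=1$ is the focusing sign and $\sigma=-1$ the defocusing sign. As $h\to\infty$, $m_h(D)$ tends to $D\Pi$, where $\Pi$ is the Riesz--Szeg\H o projection, and \eqref{inls} becomes the Calogero--Moser derivative NLS (CM-DNLS). As $h\to0$ one obtains, after rescaling $u$, the cubic NLS. Since $m_h(0)\neq0$, the nonlinearity is of long range at every finite depth.

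Our theorem describes the large-time behavior of every solution that is bounded in $H^1$. The velocities and masses of the localized waves, and the amplitude of the radiation, are read off from one analytic function, the transmission coefficient of the initial datum. Infinitely many eigenvalues, multiple eigenvalues and spectral singularities are all allowed.

The proof uses neither an explicit formula nor the solution of an inverse problem. We show that the generalized eigenfunctions of moderate growth form a two-dimensional space, which is the range of an explicit projection. The projection is holomorphic \emph{across} the continuous spectrum and is bounded in terms of the mass alone. The flow acts on these planes by transfer matrices, and complex analysis of these matrices identifies the limits of the solution at the scales $1$ and $\sqrt t$.

Equation \eqref{inls} was derived by Pelinovsky \cite{Pel}, and Pelinovsky and Grimshaw \cite{PG} introduced its spectral transform. Bright multisolitons were constructed by Tutiya \cite{Tut}. Well-posedness was studied by de Moura \cite{dM}, de Moura and Pilod \cite{dMP}, and Chapouto, Forlano and Laurens \cite{CFL}. Hadama \cite{Had} treated small data in $L^2$. We know of no earlier rigorous description of the long-time behavior of large solutions of \eqref{inls} that vanish at infinity.

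Much more is known at the two ends of the family. For $h=\infty$, G\'erard and Lenzmann \cite{GL} studied the Lax pair and the multisolitons, and Killip, Laurens and Vi\c san \cite{KLV} proved an explicit formula. Chen \cite{C1} combined this formula with the distorted Fourier transform (see also \cite{FR}) to prove scattering of all defocusing solutions in $L^2_+$. That paper is our starting point. Further scattering results are in \cite{Li,KLMV}. In the focusing case, finite-time blow-up was found in \cite{KKK}, and soliton resolution was proved by Kim and Kwon \cite{KK} and, for a class of data in $L^2_+$, by Tian and Zhang \cite{TZ}. For the Benjamin--Ono equation see \cite{GGM}. For the cubic NLS, asymptotics for weighted data are due to Deift and Zhou \cite{DZ} and, in the focusing case with generic spectrum, to Borghese, Jenkins and McLaughlin \cite{BJM}. Chen \cite{C2} recently treated all defocusing $L^2$ data.

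Several ideas are borrowed. The projection in Proposition \ref{bundle} imitates the construction of instantons in \cite{ADHM}. Transfer matrices that are analytic across the spectrum are used by Bilman and Miller \cite{BM1}. The principle that limit points are reflectionless is familiar from Remling's work \cite{Rem}. The differentiation in Step 2 of Proposition \ref{local} was suggested by Shkarin's argument for the Volterra operator \cite{Shk}. The use of Weber's equation at the scale $\sqrt t$ goes back to Its \cite{Its}.

\subsection{The Lax pair}
We write $\ip fg=\int f\bar g$, $\|\cdot\|$ for the $L^2$ norm, and $\cF$ for the unitary Fourier transform. Let $\Pi_h$ be convolution with
\[
\frac{i}{2h}\,\frac1{1-e^{-\pi(x+i0)/h}} .
\]
Then $D\Pi_h=m_h(D)$, the kernel of $\Pi_h-\Pi$ is bounded, and $\Pi_h-\Pi_h^*$ has the constant kernel $i/2h$. For $u\in H^1$ set
\[
L^+=D-\sigma u\Pi_h\bar u,\qquad L^-=(L^+)^*,\qquad P=-iD^2+2i\sigma u\,m_h(D)\bar u .
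\]
Up to a rank-one term this is the Lax pair of \cite{CFL}. Equation \eqref{inls} reads $\partial_tu=Pu$. The operators $L^\pm$ are bounded perturbations of $D$, and
\begin{equation}\label{rank1}
L^--L^+=i\gamma\ip{\cdot}{u}u,\qquad \gamma=\frac{\sigma}{2h}.
\end{equation}

\subsection{Global well-posedness}
We use the local theory in the following form.
\begin{theorem}[\cite{dMP,CFL}]\label{lwp}
Equation \eqref{inls} is locally well-posed in $H^1(\R)$, with an existence time that depends only on the norm of the datum. On compact time intervals, each solution is a limit in $C_tH^1$ of smooth solutions, that is, of solutions that belong to $C_tH^k$ for every $k$.
\end{theorem}
The following consequence of the conservation laws is proved in the Appendix.
\begin{proposition}\label{gwp}
Let $u_0\in H^1$. If $\sigma=-1$, or if $\sigma=1$ and $\|u_0\|^2<2\pi$, then the solution is global and bounded in $H^1$.
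\end{proposition}

\subsection{The transmission coefficient}
Let $\C_\sigma=\{\sigma\Im\lambda>0\}$. By \eqref{rank1}, $L^+-\lambda$ is invertible for $\lambda\in\C_\sigma$. Define
\begin{equation}\label{adef}
\phi=(L^+-\lambda)^{-1}u,\qquad a_u(\lambda)=1+i\gamma\ip\phi u .
\end{equation}
Then
\begin{equation}\label{schur}
(L^--\lambda)\phi=a_uu,\qquad |a_u|^2=1-2\gamma\Im\lambda\,\|\phi\|^2\le1 .
\end{equation}
We shall see that $a_u$ is conserved. Its zeros $\lambda_j$, listed with multiplicity, are the eigenvalues of $L^-$ in $\C_\sigma$. There are none if $\sigma=-1$, and $\Im\lambda_j\le\pi/2h$ if $\sigma=1$ (Lemma \ref{zeros}). Canonical factorization \cite[Ch.~II]{Gar} gives a positive measure $\nu$ with
\[
-\log|a_u(\lambda)|=\sum_j\log\Bigl|\frac{\lambda-\bar\lambda_j}{\lambda-\lambda_j}\Bigr|+\int_\R\frac{|\Im\lambda|}{|\lambda-s|^2}\,d\nu(s).
\]
Let $\nu_{\rm s}$ be the singular part of $\nu$, so that
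\[
2h\,\nu=\rho\,d\xi+2h\,\nu_{\rm s},\qquad \rho(\xi)=-\frac{2h}{\pi}\log|a_u(\xi)| .
\]
Since $a_u(i\sigma N)=1-|\gamma|\|u\|^2/N+O(N^{-2})$ as $N\to\infty$,
\begin{equation}\label{trace}
\|u\|^2=4h\sum_j\Im\lambda_j+\int\rho+2h\,\nu_{\rm s}(\R).
\end{equation}

In the spirit of \cite{KT}, we call $w\in H^1\setminus\{0\}$ a \emph{breather} if $a_w$ is a Blaschke product whose zeros are simple and lie on one vertical line. A breather with a single zero $\lambda=\xi+i\eta$ is, up to phase and translation, the soliton (Lemma \ref{soliton})
\[
Q_\lambda(x)=\frac{\sqrt{\eta\sin2h\eta}\;e^{i\xi x}}{\cosh\eta(x-ih)},\qquad 0<\eta<\frac\pi{2h}.
\]
It travels with velocity $2\xi$, and its mass $4h\eta$ takes every value in $(0,2\pi)$.

\subsection{Main result}
For $f\in L^2$ and $t>0$, let $\fm_t[f]=2t|f(2t\xi)|^2d\xi$. Weak convergence of measures is tested against bounded continuous functions. We call $R(t)$ a \emph{modified free wave of density $\rho$} if
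\[
R(t)=e^{it\partial_x^2}\cF^{-1}G_t,\qquad |G_t|=\sqrt\rho,\qquad \|\cF^{-1}G_t\|_{L^2(|x|>\varepsilon\sqrt t)}\to0\quad\text{for all }\varepsilon>0 .
\]
By the formula for the Schr\"odinger kernel, the last condition implies
\begin{equation}\label{dollard}
R(t,x)=(2it)^{-1/2}e^{ix^2/4t}G_t(x/2t)+o_{L^2}(1).
\end{equation}

\begin{theorem}\label{main}
Let $u$ be a solution of \eqref{inls} on $[0,\infty)$ that is bounded in $H^1$, and let $\lambda_j,\rho,\nu_{\rm s}$ be associated with $u(0)$. Then
\[
u(t)=S(t)+R(t)+Z(t),
\]
with the following properties as $t\to\infty$.
\begin{enumerate}
\item[(i)] $S(t)$ is a finite sum of breathers $w_k(t)$, with $\sum_{k\ne l}\|w_kw_l\|_{L^1}\to0$. Their zeros together form a subfamily of $(\lambda_j)$ that contains any given $\lambda_j$ for large $t$. Moreover,
\[
\|u(t)-S(t)\|_{L^\infty}\to0,\qquad \fm_t[S(t)]\rightharpoonup4h\sum_j\Im\lambda_j\,\delta_{\Re\lambda_j}.
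\]
\item[(ii)] $R(t)$ is a modified free wave of density $\rho$.
\item[(iii)] $\fm_t[Z(t)]\rightharpoonup2h\,\nu_{\rm s}$. In particular, $Z(t)\to0$ in $L^2$ if and only if $\nu_{\rm s}=0$.
\item[(iv)] If the $\lambda_j$ are simple and have distinct real parts, the breathers are solitons $e^{i\theta_j(t)}Q_{\lambda_j}(\cdot-x_j(t))$, and $x_j(t)=2t\Re\lambda_j+O(1)$ for each $j$.
\end{enumerate}
If $\sigma=-1$, there are no $\lambda_j$ and $\nu_{\rm s}=0$.
\end{theorem}

\begin{corollary}
Let $u_0\in H^1(\R)$.
\begin{enumerate}
\item[(a)] If $\sigma=-1$, then $\|u(t)\|_{L^\infty}\to0$ and $u(t)-R(t)\to0$ in $L^2$. In particular $|\cF u(t)|\to\sqrt\rho$ in $L^2$.
\item[(b)] If $\sigma=1$ and $\|u_0\|^2<2\pi$, the conclusions of Theorem \ref{main} hold.
\end{enumerate}
\end{corollary}

\begin{remark}
Negative times follow from the symmetry $u\mapsto\overline{u(-t,-x)}$.
\end{remark}
\begin{remark}
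Breathers do not disperse. If $u(0)$ is a breather with zeros on $\Re\lambda=\kappa$ and $u$ is bounded in $H^1$, then $\{u(t,\cdot+2\kappa t):t\ge0\}$ is precompact in $L^2$. See the end of Section \ref{secsol}.
\end{remark}
\begin{remark}
One has $\nu_{\rm s}=0$ whenever $a_u$ extends holomorphically across $\R$. By the analytic Fredholm theorem this includes all compactly supported data. We do not construct data with $\nu_{\rm s}\neq0$. For the cubic NLS, the rogue waves of infinite order \cite{BM2} are $L^2$ solutions that contain no solitons and decay only like $t^{-1/3}$, and $Z$ leaves room for waves of this kind.
\end{remark}
\begin{remark}
We do not compute the phase of $G_t$. For the cubic NLS, the usual ansatz with a fixed profile and a logarithmic phase fails without weights \cite{C2}. For focusing data of mass at least $2\pi$, boundedness in $H^1$ is a hypothesis.
\end{remark}

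\subsection*{Structure of the paper}
Section \ref{s2} constructs the planes of generalized eigenfunctions and the Jost sections. Section \ref{s3} represents the flow by transfer matrices. Section \ref{s4} proves Theorem \ref{main}. The Appendix contains the operator identities, the energy bound, the identification of the soliton, and the function theory that we use.

\section{Preliminaries}\label{s2}
The scaling $u\mapsto\mu^{1/2}u(\mu^2t,\mu x)$ replaces $h$ by $h/\mu$. From now on $h=\pi$, so $\gamma=\sigma/2\pi$. We write $\lambda=\xi+i\eta$, and we assume that the solution is not zero.

\subsection{Generalized eigenfunctions}
We use a second Lax operator, which is self-adjoint:
\[
F=(1+e^{-2\pi D})^{-1},\qquad L=D-\sigma uF\bar u,\qquad P_0=-iD^2+2i\sigma uDF\bar u .
\]
Operators act on functions of a variable $y$, and $x\in\R$ denotes a \emph{base point}. Put
\[
p=\frac1{2\cosh\frac{y-x}2},\qquad Y=\tanh\frac{y-x}2,\qquad \chi=\frac{1-Y}2,\qquad b=pu .
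\]
Then $p^2=\chi(1-\chi)=\frac14(1-Y^2)$, $\|p\|=1$, $\partial_xp=\frac12Yp$, $\partial_x\chi=p^2$, and $\int\|b\|^2dx=\|u\|^2$. The following identities are checked in the Appendix.

\begin{lemma}\label{ident}
For $u,\phi\in H^1$,
\begin{align}
pL^+\phi&=(L-\tfrac i2Y)p\phi-i\gamma\ip{\chi\phi}u\,b,\label{id1}\\
[L,Y]&=-2ip^2+2i\gamma\ip\cdot b\,b.\label{id2}
\end{align}
For a smooth solution, with $\Theta=P_0-YL+\frac i4$,
\begin{equation}\label{id3}
pP=\Theta p,\qquad [Y,\Theta]=4p^2L,\qquad \partial_tL=[P_0,L].
\end{equation}
\end{lemma}

Let $\fH=L^2\oplus\C$. For $e=(f,c)$ and $e'=(f',c')$ set
\[
\|e\|^2=|\gamma|\|f\|^2+|c|^2,\qquad \cJ(e,e')=\gamma\ip f{f'}+c\bar c',\qquad \mathbf e=(0,1).
\]
If $\sigma=1$, then $\cJ$ is the inner product of $\fH$. Define
\[
\cD(\lambda)e=(L-\lambda-\tfrac i2Y)f-cb,\qquad \cE_\lambda=\ker\cD(\lambda)\subset H^1\oplus\C .
\]
By \eqref{id1}, one should think of $f/p$ as a generalized eigenfunction of $L^+$.

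\begin{proposition}\label{bundle}
For $|\eta|<\frac12$, $\cE_\lambda$ is the range of a rank-two projection $\cP(\lambda)$ on $\fH$, holomorphic in $\lambda$, such that
\[
\cJ(\cP(\lambda)e,e')=\cJ(e,\cP(\bar\lambda)e'),\qquad \|\cP\|\le C,\qquad \|\mathbf e-\cP\mathbf e\|\le C\|b\| .
\]
Here $C$ depends only on $\|u\|$ and $\frac12-|\eta|$. If $u_n\rightharpoonup w$ in $H^1$, then $\cP_{u_n}\to\cP_w$ in norm, locally uniformly in $\lambda$.
\end{proposition}
\begin{proof}
Let $\cD^\dagger(\lambda)g=\bigl((L-\lambda+\frac i2Y)g,\,-\gamma\ip gb\bigr)$, so that $\cJ(e,\cD^\dagger(\bar\lambda)g)=\gamma\ip{\cD(\lambda)e}g$. By \eqref{id2},
\[
\cD\cD^\dagger=(L-\lambda)^2+\tfrac14Y^2+\tfrac i2[L,Y]+\gamma\ip\cdot bb=(L-\lambda)^2+\tfrac14 .
\]
Since $L$ is self-adjoint, this operator is invertible for $|\eta|<\frac12$. Hence
\[
\cP=1-\cD^\dagger\bigl((L-\lambda)^2+\tfrac14\bigr)^{-1}\cD
\]
is a projection onto $\cE_\lambda$. It is built from $Y$, $b$ and bounded functions of $L$, and $\cD\mathbf e=-b$. This gives the symmetry and the bounds. The rank is constant along the path $\theta u$, $0\le\theta\le1$. For $u=0$ the kernel is spanned by $\mathbf e$ and $(pe^{i\lambda y},0)$, so the rank is two.

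If $u_n\rightharpoonup w$ in $H^1$, then $u_nF\bar u_n\to wF\bar w$ strongly and $pu_n\to pw$ in $L^2$. So $\cP_{u_n}$ and its adjoint converge strongly. For projections of the same finite rank this implies convergence in norm. Vitali's theorem gives the uniformity.
\end{proof}

Three consequences will be used freely. First, $\cJ$ pairs $\cE_\lambda$ with $\cE_{\bar\lambda}$ in a uniformly nondegenerate way. Second, $\cJ$ is uniformly nondegenerate on $\cE_\lambda$ itself if $\sigma=1$, and also if $\sigma=-1$ and $|\eta|\le\eta_0(\|u\|)$, because $\cP(\bar\lambda)-\cP(\lambda)=O(\eta)$. Third, applying $\cP(\lambda)$ to an orthonormal basis of $\cE_{\lambda_0}$ gives a holomorphic frame on a disc around $\lambda_0$, with uniform radius and bounds.

To move the base point, define
\[
\nabla_x(f,c)=\bigl(\partial_xf-\tfrac12Yf,\ \partial_xc-i\gamma\ip fb\bigr).
\]
From \eqref{id2} one finds $\cD\nabla_x=(\partial_x-\frac12Y)\cD$. Thus the bounded linear equation $\nabla_xe=0$ preserves $\cE_\lambda$, for every $\lambda\in\C$. We call its solutions \emph{parallel} in $x$.

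For $e\in\cE_\lambda$ and $e'\in\cE_\mu$, the identity $\ip{\cD(\lambda)e}{f'}-\ip f{\cD(\mu)e'}=0$ reads
\[
\ip{Yf}{f'}+i\bar c'\ip fb-ic\ip b{f'}=i(\lambda-\bar\mu)\ip f{f'} .
\]
For parallel sections this says
\begin{equation}\label{Jx}
\partial_x\cJ(e,e')=i\gamma(\lambda-\bar\mu)\ip f{f'} .
\end{equation}
Finally, if $\phi\in H^1$, the parallel sections with first component $p\phi$ are $e=(p\phi,\,c_-+i\gamma\ip{\chi\phi}u)$ with $c_-\in\C$. By \eqref{id1},
\begin{equation}\label{par}
\cD(\lambda)e=p\bigl((L^+-\lambda)\phi-c_-u\bigr).
\end{equation}

\subsection{The Jost sections}
Let $\lambda\in\C_\sigma$ and $a=a_u$. Let $\phi$ be as in \eqref{adef}, and $\phi^\sharp=(L^--\bar\lambda)^{-1}u$. By \eqref{par} and \eqref{rank1},
\begin{align*}
v&=(f,c)=\bigl(p\phi,\ 1+i\gamma\ip{\chi\phi}u\bigr)\in\cE_\lambda,\\
v^\sharp&=(f^\sharp,c^\sharp)=\bigl(p\phi^\sharp,\ 1-i\gamma\ip{(1-\chi)\phi^\sharp}u\bigr)\in\cE_{\bar\lambda}
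\end{align*}
are parallel. As $x$ goes from $-\infty$ to $+\infty$, $v$ goes from $\mathbf e$ to $a\mathbf e$, and $v^\sharp$ goes from $\bar a\mathbf e$ to $\mathbf e$. The map $u\mapsto\overline{u(-\cdot)}$ exchanges the two sections and preserves $a$. So each statement about $v$ has a mirror image for $v^\sharp$. By \eqref{Jx},
\begin{equation}\label{Jv}
\cJ(v,v^\sharp)=a,\qquad \cJ(v,v)=1-2\eta\gamma\ip{\chi\phi}\phi=|a|^2+2\eta\gamma\ip{(1-\chi)\phi}\phi .
\end{equation}
In particular $|a|^2\le\cJ(v,v)\le1$. We write $\omega=\cJ(\cdot,v^\sharp)$, viewed as a linear form on $\cE_\lambda$. It is holomorphic in $\lambda$, and it is nonzero for $|\eta|<\frac12$. If $\sigma=1$, then $\|v\|\le1$ and $\|\omega\|\le1$.

\begin{lemma}\label{zeros}
If $\sigma=-1$, then $a$ has no zeros. If $\sigma=1$, every zero has $\eta\le\frac12$. A zero with $\eta=\frac12$ is simple, and there $e^y\phi\in L^2$.
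\end{lemma}
\begin{proof}
Let $a(\lambda)=0$ and $K=\ip{(1-\chi)\phi}\phi>0$. Then $c=-i\gamma\ip{(1-\chi)\phi}u$, and \eqref{Jv} gives
\begin{equation}\label{cK}
\gamma(2\eta K-\|f\|^2)=|c|^2\le\gamma^2K\ip{(1-\chi)u}u .
\end{equation}
The right side is $o(K)$ as $x\to+\infty$, and $0\le\|f\|^2\le K$. This is impossible for $\sigma=-1$, and it forces $2\eta\le1$ for $\sigma=1$.

Let $\eta=\frac12$ and $\psi_x=e^x(1-\chi)\phi$. The equality in \eqref{cK} becomes $\|\psi_x\|^2=\gamma|\ip{\psi_x}u|^2$. For every $y_0$,
\[
|\ip{\psi_x}u|\le\|\psi_x\|\,\|u\|_{L^2(y>y_0)}+e^{y_0}\|\phi\|\|u\| .
\]
Taking $y_0$ large shows that $\|\psi_x\|$ is bounded. By monotone convergence, $\psi=e^y\phi\in L^2$. The kernel identity $e^y\Pi_h^*=\Pi_he^y$ and $L^-\phi=\lambda\phi$ give $L^+\psi=(\lambda-i)\psi=\bar\lambda\psi$. Now differentiate $(L^--\lambda)\phi=au$ in $\lambda$ and pair with $\psi$. This yields $a'(\lambda)\ip u\psi=-\ip\phi\psi\ne0$.
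\end{proof}

\begin{lemma}\label{bdry}
Fix $x$. There is a superharmonic function $s\ge0$ on $\C_\sigma$, with finite nontangential limits almost everywhere, such that
\[
\|v\|+\|v^\sharp\|+|a|^{-1}\le Ce^{s}.
\]
At almost every $\xi\in\R$, the functions $v,v^\sharp,a$ have nontangential limits, $a(\xi)\ne0$, and
\[
\cJ(v,v)=\cJ(v^\sharp,v^\sharp)=j(\xi),\qquad\text{where } j=1\text{ if }\sigma=1,\quad j=|a|^2\text{ if }\sigma=-1 .
\]
If $\sigma=-1$, then $\nu_{\rm s}=0$.
\end{lemma}
\begin{proof}
If $\sigma=1$, the sections are bounded, and we take $s=-\log|a|$. If $\sigma=-1$, then \eqref{Jv} gives $|c|\ge|a|$ and $\|v\|^2\le2|c|^2$. So $\log|c/a|$ is a nonnegative harmonic function. Expanding at infinity shows that it is the Poisson integral of a measure $\mu_x$ of mass $|\gamma|\ip{(1-\chi)u}u$. We take $s=\log|cc^\sharp/a^3|$. In both cases the limits exist by Fatou's theorem. By \eqref{Jx}, the boundary value $j$ of $\cJ(v,v)$ does not depend on $x$.

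If $\sigma=1$, then $|c|^2\le j\le1$. By (F1) in the Appendix, $\int-\log|c|\,d\xi\le\pi\gamma\ip{\chi u}u$. Letting $x\to-\infty$ gives $j=1$. If $\sigma=-1$, then $|a|^2\le j\le|c|^2$ and $\int\log|c/a|\,d\xi\le\pi\mu_x(\R)$. Letting $x\to+\infty$ gives $j=|a|^2$.

Finally let $\sigma=-1$. At the base point $0$ we have $|a|^{-1}\le\|v/a\|\,\|v^\sharp/a\|$. Transport $v$ to the base point $x$ and $v^\sharp$ to $-x$. The transport is bounded independently of $\lambda$, so
\[
-\log|a|\le C_x+\log|c(x)/a|+\log|c^\sharp(-x)/a| .
\]
Hence $\nu_{\rm s}$ is dominated by the sum of $\mu_x$ and its mirror image. The mass of this sum tends to zero as $x\to+\infty$.
\end{proof}

A \emph{Schur function} is a holomorphic function bounded by one.

\begin{lemma}\label{factor}
Let $\sigma=1$. Suppose that $u_n\rightharpoonup w$ in $H^1$ and $a_{u_n}=a$ for all $n$. Along a subsequence there are Schur functions $a_\ell,a_r$ on $\C_+$ such that
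\[
v_{u_n}\to a_\ell\,v_w,\qquad v^\sharp_{u_n}\to\overline{a_r}\,v_w^\sharp,\qquad a=a_\ell\,a_r\,a_w .
\]
The convergence holds in $\fH$, at each base point, locally uniformly in $\lambda$.
\end{lemma}
\begin{proof}
The functions $\phi_n(\lambda)$ are holomorphic and locally bounded in $H^1$, and $|c_n|\le1$. Along a subsequence, $v_{u_n}$ therefore converges to a parallel section $(p\tilde\phi,\tilde c)$ of $\cE_\lambda$ for the potential $w$, with $\tilde\phi\in H^1$. Let $a_\ell$ be the limit of $\tilde c$ at $x=-\infty$. By \eqref{par}, $(L_w^+-\lambda)\tilde\phi=a_\ell w$, so the section equals $a_\ell v_w$. The same argument applies to $v^\sharp$. The factorization follows from \eqref{Jv}.
\end{proof}

\section{Transfer matrix representation of the flow}\label{s3}

\subsection{Transport in time}
We write $\cE_\lambda(x,t)$, $v(x,t)$, and so on, for the objects attached to $u(t)$ and the base point $x$.

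\begin{proposition}\label{transport}
Let $u$ be an $H^1$ solution on an interval containing $0$ and $t$. Then $a_{u(t)}=a_{u(0)}$, and for $\lambda\in\C_\sigma$,
\begin{equation}\label{Jvt}
\partial_t\cJ(v,v)=4\eta\gamma\bigl(\xi\|f\|^2+\Re(c\ip bf)\bigr).
\end{equation}
For $|\eta|<\frac12$ there are isomorphisms $T(\lambda):\cE_\lambda(x_0,0)\to\cE_\lambda(x,t)$, holomorphic in $\lambda$ and compatible with transport of $x_0$ and $x$, with the following properties.
\begin{enumerate}
\item[(a)] $\cJ(T(\lambda)e,T(\bar\lambda)e')=\cJ(e,e')$.
\item[(b)] $T$ maps $v(x_0,0)$ to $v(x,t)$ and $v^\sharp(x_0,0)$ to $v^\sharp(x,t)$.
\item[(c)] Let $d$ be the determinant of $T$ in bases with $\cJ$-Gram matrices $\Gamma_0$ and $\Gamma_1$. If $\sigma=-1$, assume $|\eta|\le\eta_0$. Then
\[
|d|^2\,\frac{|\det\Gamma_1|}{|\det\Gamma_0|}=\exp\bigl(-2\eta(x-x_0-2\xi t)+O(|\eta|)\bigr).
\]
The constant depends only on $\|u\|$ and $\frac12-|\eta|$.
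\end{enumerate}
\end{proposition}
\begin{proof}
In Steps 1--3 the solution is smooth.

\medskip\noindent\textbf{Step 1: the connection.} Define
\[
\nabla_t(f,c)=\bigl(\partial_tf-\Theta f,\ \partial_tc+2i\gamma\ip{Lf}b\bigr).
\]
By \eqref{id3}, $\partial_tb=\Theta b$. Using \eqref{id2} and \eqref{id3},
\[
(\partial_t-\Theta)\cD e-\cD\nabla_te=-[L,Y]Lf-2ip^2Lf+2i\gamma\ip{Lf}bb=0 .
\]
So $\nabla_t$ maps sections of $\cE_\lambda$ to sections of $\cE_\lambda$. The first component of $[\nabla_x,\nabla_t]e$ vanishes, because $\partial_x\Theta=2p^2L=[\frac12Y,\Theta]$. An element $(0,c)$ of $\cE_\lambda$ is zero, since $b\neq0$. Hence $\nabla_x$ and $\nabla_t$ commute on $\cE_\lambda$. For $|\eta|<\frac12$ we have a flat connection on a smooth bundle of rank two, and we let $T$ be its parallel transport.

Let $e\in\cE_\lambda$ and $e'\in\cE_\mu$ be parallel in $t$. We have $\Theta+\Theta^*=-YL-LY$, so
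\[
\gamma^{-1}\partial_t\cJ(e,e')=-\ip{Lf}{Yf'}-\ip{Yf}{Lf'}-2i\ip{Lf}{c'b}+2i\ip{cb}{Lf'} .
\]
Substituting $cb=(L-\lambda-\frac i2Y)f$ and the corresponding formula for $c'b$ gives
\begin{equation}\label{Jt}
\partial_t\cJ(e,e')=-2i\gamma(\lambda-\bar\mu)\ip{Lf}{f'} .
\end{equation}
Together with \eqref{Jx} this proves (a). We also note that on $\cE_\lambda$,
\begin{equation}\label{Lf}
Lf=(\lambda+\tfrac i2Y)f+cb,\qquad \ip{Lf}f=\xi\|f\|^2+\Re(c\ip bf).
\end{equation}

\noindent\textbf{Step 2: the Jost sections.} The section $\nabla_tv$ lies in $\cE_\lambda$ and is parallel in $x$. It has the form $(p\tilde\phi,\tilde c)$ with
\[
\tilde\phi=(\partial_t-P)\phi\in H^1,\qquad \tilde c=i\gamma\,\partial_t\ip{\chi\phi}u+2i\gamma\ip{Lf}b .
\]
Since $\tilde c\to0$ as $x\to-\infty$, \eqref{par} gives $(L^+-\lambda)\tilde\phi=0$. Thus $\nabla_tv=0$. Letting $x\to+\infty$ in $\tilde c=0$ gives $\partial_ta=0$. The mirror argument applies to $v^\sharp$. This proves (b), and \eqref{Jvt} follows from \eqref{Jt} and \eqref{Lf}.

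\medskip\noindent\textbf{Step 3: the determinant.} Let $\Gamma$ be the Gram matrix of a parallel frame. Write $\tr$ for the trace of a Hermitian form on $\cE_\lambda$ relative to $\cJ$. Let $\mathbf e^\circ$ be the $\cJ$-orthogonal projection of $\mathbf e$ onto $\cE_\lambda$. Then $\|\mathbf e-\mathbf e^\circ\|\le C\|\mathbf e-\cP\mathbf e\|\le C\|b\|$. Since $c=\cJ(e,\mathbf e)$,
\[
\tr|c|^2=\cJ(\mathbf e^\circ,\mathbf e^\circ)=1-\cJ(\mathbf e-\mathbf e^\circ,\mathbf e-\mathbf e^\circ)=1+O(\|b\|^2).
\]
As $\tr\cJ=2$, we get $\tr(\gamma\|f\|^2)=1+O(\|b\|^2)$. By \eqref{Jx}, \eqref{Jt} and \eqref{Lf},
\[
\partial_x\log|\det\Gamma|=-2\eta+O(|\eta|\|b\|^2),\qquad \partial_t\log|\det\Gamma|=4\eta\xi+O_\lambda(\|b\|).
\]
Integrate along the path $(x_0,0)\to(X,0)\to(X,t)\to(x,t)$ and let $X\to\infty$. The error on the middle leg tends to zero. The error on the other legs is $O(|\eta|\|u\|^2)$. This proves (c).

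\medskip\noindent\textbf{Step 4: $H^1$ solutions.} By \eqref{Lf}, a parallel section satisfies $|\partial_t\|e\|^2|\le C\|e\|^2$, where $C$ depends only on $|\lambda|$ and $\|u\|$. Approximate $u$ by smooth solutions. For $x_0=x=0$, the operators $T\cP$ are then locally bounded in $\lambda$, and the projections at both ends converge in norm. So a subsequence converges, and all assertions pass to the limit. For other base points we compose with transport in $x$.
\end{proof}

\subsection{Representation by the Jost sections}
Let $\lambda\in\C_\sigma$ with $|\eta|<\frac12$. Choose bases at both ends, and use the indices $0$ and $1$ for $(x_0,0)$ and $(x,t)$. For the row $\omega=(\omega^1,\omega^2)$, let $\omega^\perp$ be the column $(\omega^2,-\omega^1)$. For the column $v=(v^1,v^2)$, let $v^\perp$ be the row $(v^2,-v^1)$. The matrix $M=[\omega^\perp,v]$ has determinant $\omega(v)=a$.

By (a) and (b), $Tv_0=v_1$ and $\omega_1T=\omega_0$. The second relation gives $T\omega_0^\perp=d\,\omega_1^\perp$. Therefore
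\begin{equation}\label{rep}
TM_0=M_1\diag(d,1),\qquad aT=d\,\omega_1^\perp v_0^\perp+v_1\omega_0 .
\end{equation}
The Jost sections live in a half-plane, while $T$ is holomorphic across the real axis. Formula \eqref{rep} carries all the dynamical information that we need, except at zeros on the edge of the strip.

\begin{lemma}\label{edge}
Let $\sigma=1$ and $a(\xi+\frac i2)=0$. At this zero,
\[
\|v(x,t)\|^2\le Ce^{-(x-2\xi t)},\qquad \|v^\sharp(x,t)\|^2\le Ce^{x-2\xi t}.
\]
\end{lemma}
\begin{proof}
Here $\|v\|^2=\gamma K$, with $K$ as in \eqref{cK}. By \eqref{Jvt} and \eqref{cK}, $\partial_t\log K\to2\xi$ as $x\to+\infty$, locally uniformly in $t$. Also, $e^xK(x,t)$ increases in $x$ to $\|e^{y/2}\phi(t)\|^2$, which is finite by Lemma \ref{zeros}. Hence $e^xK(x,t)\le e^{2\xi t}\|e^{y/2}\phi(0)\|^2$. For $v^\sharp$, apply this bound to $\overline{u(-t,-x)}$.
\end{proof}

\section{Proof of the main theorem}\label{s4}
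Let $u$ be as in Theorem \ref{main}, and let $a=a_{u(0)}$. Put
\[
\fm_{\rm sol}=4\pi\sum_j\Im\lambda_j\,\delta_{\Re\lambda_j},\qquad \fm=\fm_{\rm sol}+2\pi\nu .
\]
In Sections \ref{secloc} and \ref{secsol} we assume $\sigma=1$.

\subsection{Local limits}\label{secloc}
The \emph{spectrum} of a Schur function consists of its zeros and the support of its measure $\nu$.

\begin{proposition}\label{local}
Suppose that $t_n\to\infty$, $x_n/2t_n\to\kappa\in[-\infty,\infty]$, and $u(t_n,\cdot+x_n)\rightharpoonup w$ in $H^1$. Let $a=a_\ell a_ra_w$ as in Lemma \ref{factor}.
\begin{enumerate}
\item[(i)] $a_ra_w$ has no spectrum in $\{\xi<\kappa\}$, and $a_\ell a_w$ has none in $\{\xi>\kappa\}$.
\item[(ii)] Either $w=0$, or $w$ is a breather with zeros on the line $\xi=\kappa$.
\item[(iii)] If $\lambda_j$ is a simple zero of $a$ and $a_w(\lambda_j)=0$, then $x_n-2t_n\Re\lambda_j$ is bounded.
\end{enumerate}
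\end{proposition}
\begin{proof}
Let $T_n$ be the transport from $(x_0,0)$ to $(x_n+x,t_n)$. The index $n$ refers to the second point.

\medskip\noindent\textbf{Step 1: proof of (i).} Fix a rectangle $\mathcal K=I\times[0,\eta_1]$, where $I\subset(-\infty,\kappa)$ is compact and $\eta_1<\frac12$. Use orthonormal bases. On a slightly larger rectangle, Proposition \ref{transport}(c) gives $|d_n|\le C$ for large $n$, and $d_n\to0$ where $\eta>0$. By \eqref{rep}, $\|T_n\|\le C/|a|$ there.

On the real axis, $\cP$ is an orthogonal projection and $T_n$ is an isometry. So $s_n=\log^+\|T_n\cP\|$ vanishes there, and its extension by zero to $\eta<0$ is subharmonic. It is bounded by $C-\log|a|$, which is locally integrable up to the axis by (F3). The sub-mean inequality bounds $s_n$ uniformly near $\mathcal K$. Comparison with a harmonic function that vanishes on the axis then gives $s_n\le C\eta$ on $\mathcal K$. Here $C$ does not depend on $n$, $x_0$ or $x$.

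Using \eqref{rep} again, $\|v_n\|\,\|\omega_0\|\le|a|e^{C\eta}+|d_n|$. In the limit,
\[
|a_\ell|\,\|v_w(x)\|\,\|\omega(x_0,0)\|\le|a|e^{C\eta}\qquad\text{on }\mathcal K\cap\C_+ .
\]
Let $x\to-\infty$ and $x_0\to+\infty$. Both norms tend to one, since $v_w$, $v^\sharp$ and $\cP\mathbf e$ tend to $\mathbf e$. Thus $|a_ra_w|\ge e^{-C\eta}$ on $\mathcal K$. By (F1), $a_ra_w$ has no zeros in $\mathcal K$ and no measure inside $I$.

A zero of $a$ with $\eta=\frac12$ and $\xi<\kappa$ is simple, and it is a zero of $a_\ell$ by Lemma \ref{edge}. This proves the first half of (i). The second half follows in the same way from the formula $aT^{-1}=d^{-1}\omega_0^\perp v_1^\perp+v_0\omega_1$.

If $\kappa$ is infinite, $a_w$ has no spectrum, and $w=0$ by \eqref{trace}. Let $\kappa$ be finite. To prove (ii), we must exclude an atom at $\kappa$ and multiple zeros of $a_w$.

\medskip\noindent\textbf{Step 2: no atom.} Take $x_0=x=0$. Use holomorphic frames on a disc centered at $\kappa$, chosen to converge as $n\to\infty$. For a constant row $l$ and a constant column $k$, put
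\[
A_n=(l\omega_n^\perp)(v_0^\perp k),\qquad B_n=(lv_n)(\omega_0k),\qquad \tau_n=lT_nk .
\]
The functions $A_n,B_n$ are uniformly bounded on the upper half of the disc, and $a\tau_n=d_nA_n+B_n$. Therefore
\begin{equation}\label{wr}
W_n:=A_n'B_n-A_nB_n'+\frac{d_n'}{d_n}A_nB_n=d_n^{-1}\bigl((a\tau_n)'B_n-a\tau_nB_n'\bigr).
\end{equation}
By Proposition \ref{transport}(c), $\log\bigl(d_ne^{-i(\lambda x_n-\lambda^2t_n)}\bigr)$ has bounded real part on the whole disc. On a smaller disc it follows that $d_n'/d_n=i(x_n-2\lambda t_n)+O(1)$. Hence
\begin{equation}\label{wrlim}
\frac{W_n}{t_n}\to2i(\kappa-\lambda)\,a_\ell a_r\,(l\omega_w^\perp)(lv_w)(v_0^\perp k)(\omega_0k).
\end{equation}

Let $\alpha=\nu(\{\kappa\})$ and $\zeta=-1/(\lambda-\kappa)$, so that $|a|\le e^{-\alpha\Im\zeta}$. For large $N$, the half-plane $\Im\zeta>N-1$ lies in the smaller disc. On $\Im\zeta\ge N$ we use Cauchy's estimates in $\zeta$, noting that $d\lambda/d\zeta=\zeta^{-2}$. The first expression in \eqref{wr} gives $|\zeta^{-2}W_n|\le Ct_n$. The second gives $|\zeta^{-2}W_n|\le C_ne^{-\alpha\Im\zeta}$, because $\tau_n$ is holomorphic at $\kappa$. By the Phragm\'en--Lindel\"of principle,
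\[
|\zeta^{-2}W_n|\le Ct_n\,e^{-\alpha(\Im\zeta-N)} .
\]
So the right side of \eqref{wrlim} has type at least $\alpha$ at $\kappa$, in the sense of (F2).

Define the type of a vector as the least type of its coordinates. The type of a Jost section $v$ does not depend on the base point, since the transport and its inverse are bounded near $\kappa$. It is at most the type of $c$, which is at most $\gamma\ip{\chi u}u$ by (F1). Letting $x\to-\infty$ shows that $v$ has type zero. The same holds for $\omega$, and for both potentials $u(0)$ and $w$.

We can thus choose $l$ and $k$ so that the last four factors in \eqref{wrlim} have type zero. Then $a_\ell a_r$ has type at least $\alpha$, and $a_w$ has type zero. So $a_w$ has no atom at $\kappa$.

\medskip\noindent\textbf{Step 3: simple zeros.} Let $\lambda_j$ be a zero of $a$ of order $m$, with $\Re\lambda_j=\kappa$. By Lemma \ref{zeros} we may assume $\Im\lambda_j<\frac12$. Repeat the computation of $W_n$ on a disc centered at $\lambda_j$. By \eqref{wr}, $W_n$ vanishes at $\lambda_j$ to order at least $m-1$. Choose $l$ and $k$ so that the last four factors in \eqref{wrlim} are nonzero at $\lambda_j$. Then $a_\ell a_r$ vanishes to order at least $m-1$, and $a_w$ to order at most one. This proves (ii).

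\medskip\noindent\textbf{Step 4: proof of (iii).} Here $a_\ell a_r(\lambda_j)\ne0$, so $\|v_n\|$ and $\|v_n^\sharp\|$ are bounded below at $\lambda_j$. If $\Im\lambda_j=\frac12$, apply Lemma \ref{edge}. Otherwise \eqref{rep} gives $d_n\omega_n^\perp v_0^\perp=-v_n\omega_0$ at $\lambda_j$. So $|d_n|$ is bounded above and below, and Proposition \ref{transport}(c) applies.
\end{proof}

\subsection{The solitons}\label{secsol}
\begin{proposition}\label{sol}
There is $S(t)$ satisfying (i) and (iv) of Theorem \ref{main}. Moreover,
\[
\fm_t[u(t)]\rightharpoonup\fm,\qquad \fm_t[u(t)-S(t)]\rightharpoonup2\pi\nu .
\]
\end{proposition}
\begin{proof}
\textbf{Step 1: the distribution of mass.} Let $\kappa\in\R$ not be an atom of $\fm$, and take $x_n=2\kappa t_n$. By Proposition \ref{local}, $w=0$, and $a_\ell$ carries exactly the part of the spectrum of $a$ in $\{\xi<\kappa\}$. Also $c(x_n,t_n)\to a_\ell$. Since $\|L^+u(t)\|$ is bounded, we have, uniformly in $n$,
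\[
c(x_n,t_n;iN)=1-\frac\gamma N\ip{\chi u(t_n)}{u(t_n)}+O(N^{-2}).
\]
By (F1), $\ip{\chi u(t_n)}{u(t_n)}\to\fm((-\infty,\kappa))$. The total masses agree by \eqref{trace}, so $\fm_t[u(t)]\rightharpoonup\fm$.

\medskip\noindent\textbf{Step 2: every eigenvalue is captured.} Let $t_n\to\infty$. The profile decomposition in $H^1$ \cite{Ger,HK} gives a subsequence, points $x_n^k$ with $|x_n^k-x_n^l|\to\infty$ for $k\ne l$, and nonzero weak limits $w^k$ of $u(t_n,\cdot+x_n^k)$, such that
\[
\lim_{K\to\infty}\limsup_{n\to\infty}\Bigl\|u(t_n)-\sum_{k\le K}w^k(\cdot-x_n^k)\Bigr\|_{L^\infty}=0 .
\]
There may be finitely many profiles, or none. By Proposition \ref{local} they are breathers. We claim that the zeros of all the $a_{w^k}$ together are exactly the $\lambda_j$, with multiplicity.

Let $\Delta\subset\C_+$ be a closed disc centered at $\lambda_j$ and containing no other zero of $a$. There is $\delta>0$ such that $c(x,t;\cdot)$ has no zero on $\partial\Delta$ whenever $|u(t)|\le\delta$ on $[x-\delta^{-1},x+\delta^{-1}]$. Otherwise Lemma \ref{factor}, with $w=0$, would produce a divisor $a_\ell$ of $a$ with a zero on $\partial\Delta$.

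Take $K$ large, then $X$ large, then $n$ large. The smallness condition holds for all $x$ outside the intervals $(x_n^k-X,x_n^k+X)$, $k\le K$. So the number of zeros of $c(x,t_n;\cdot)$ in $\Delta$ is locally constant there. It is zero near $x=-\infty$, and it is the order of $a$ at $\lambda_j$ near $x=+\infty$. By Lemma \ref{factor}, $c(x_n^k\pm X,t_n)\to a_\ell\,c_{w^k}(\pm X)$, and $c_{w^k}(\pm X)$ is close to $a_{w^k}$ or $1$, respectively. By Hurwitz's theorem, the number of zeros increases across the $k$-th interval by the order of $a_{w^k}$ at $\lambda_j$. This proves the claim. By \eqref{trace}, $\sum_k\|w^k\|^2=\fm_{\rm sol}(\R)$.

\medskip\noindent\textbf{Step 3: all times.} Consider finite families of breathers $w_k$, with zeros on lines $\xi=\kappa_k$, whose zeros together form a subfamily of $(\lambda_j)$. With $S=\sum w_k$, let $\epsilon(t)$ be the infimum over such families of
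\begin{multline*}
\|u(t)-S\|_{L^\infty}+\Bigl(\fm_{\rm sol}(\R)-\sum_k\|w_k\|^2\Bigr)\\
+\sum_k\int|w_k|\Bigl(|u(t)-w_k|+\sum_{l\ne k}|w_l|+|w_k|\min\bigl(1,|\tfrac x{2t}-\kappa_k|\bigr)\Bigr)dx .
\end{multline*}
In Step 2, for fixed $K$, the last sum tends to zero as $n\to\infty$. The first two terms are small when $K$ is large. So every sequence $t_n\to\infty$ has a subsequence along which $\epsilon\to0$. Hence $\epsilon(t)\to0$. Choose a family that attains the infimum up to $1/t$. Then (i) holds, and $|u|^2-|S|^2-|u-S|^2\to0$ in $L^1$. With Step 1 this gives the limit of $\fm_t[u-S]$.

Under the hypothesis of (iv), each breather has one zero and is a soliton by Lemma \ref{soliton}. Since $\int|w_k||u-w_k|\to0$, every weak limit of $u(t,\cdot+x_j(t))$ has the form $e^{i\theta}Q_{\lambda_j}$. Proposition \ref{local}(iii) then bounds $x_j(t)-2t\Re\lambda_j$.
\end{proof}

If $u(0)$ is a breather, Proposition \ref{local}(iii) places every profile of Step 2 at bounded distance from $2\kappa t_n$. So there is only one profile, and it has the full mass. This is the precompactness stated in the introduction.

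\subsection{The radiation}
Now let $\sigma=\pm1$, and define
\[
g_t(\xi)=(2it)^{1/2}e^{-it\xi^2}u(t,2t\xi),\qquad W(t,\xi)=\int\Bigl|g_t\Bigl(\xi+\frac r{2\sqrt t}\Bigr)\Bigr|^2\frac{dr}{1+r^2}.
\]

\begin{proposition}\label{rad}
For almost every $\xi_0$ the following holds. If $t_n\to\infty$ and $W(t_n,\xi_0)$ is bounded, then a subsequence of the functions $r\mapsto g_{t_n}(\xi_0+r/2\sqrt{t_n})$ converges weakly in $L^2_{\rm loc}$ to a constant of modulus $\sqrt{\rho(\xi_0)}$.
\end{proposition}
\begin{proof}
Let $\xi_0$ be a point at which the conclusions of Lemma \ref{bdry} hold for $u(0)$ and the base point $0$. We work at time $t_n$ and write
\[
x=2t_n\xi_0+\sqrt{t_n}\,r,\qquad \lambda=\xi_0+\zeta/\sqrt{t_n}.
\]
Error terms are uniform for bounded $(r,\zeta)$. We pass to subsequences without comment.

\medskip\noindent\textbf{Step 1: the limiting system.} Let $k=pe^{i\xi_0y}$, $q_n(r)=\sqrt{t_n}\ip bk$ and $\beta_n(r)=\sqrt{t_n}\|b\|$. By hypothesis, $\beta_n$ and $q_n$ are bounded in $L^2_{\rm loc}$. Let $q$ be the weak limit of $q_n$. It is also the weak limit of $\sqrt{t_n}\,e^{-i\xi_0x}u(t_n,x)$, of which $q_n$ is a mollification. Since $x^2/4t_n=\xi_0x-t_n\xi_0^2+r^2/4$, it suffices to prove that
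\begin{equation}\label{goal}
q(r)=q_0e^{ir^2/4},\qquad |q_0|^2=-\log|a(\xi_0)| .
\end{equation}

The translates $u(t_n,\cdot+x)$ tend weakly to zero. By Proposition \ref{bundle}, the quantities $\Phi=\ip fk$ and $c$ are coordinates on $\cE_\lambda$, and $f=\Phi k+o(\|e\|)$. In particular $\|\bar uf\|=o(\|e\|)$, and $\cJ$ tends to $\gamma|\Phi|^2+|c|^2$.

For a parallel section, $\partial_x\Phi=\ip{Yf}k$. Pair $\cD e=0$ with $k$ and use $Dk=(\xi_0+\frac i2Y)k$. This gives
\[
\partial_x\Phi=i(\lambda-\xi_0)\Phi+ic\ip bk+i\sigma\ip{F\bar uf}{\bar uk},\qquad \partial_xc=i\gamma\ip fb .
\]
Since $\|\bar uk\|=\|b\|$, we obtain
\begin{equation}\label{zs}
\partial_r\binom\Phi c=\bigl(i\zeta E+U_n+o(\beta_n)\bigr)\binom\Phi c,\qquad E=\begin{pmatrix}1&0\\0&0\end{pmatrix},\quad U_n=\begin{pmatrix}0&iq_n\\i\gamma\bar q_n&0\end{pmatrix}.
\end{equation}
Solutions with convergent initial values are equicontinuous. They converge locally uniformly to solutions of the system with $U$ in place of $U_n$, where $U$ is built from $q$.

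\medskip\noindent\textbf{Step 2: the limiting transfer matrix.} By \eqref{schur} and \eqref{Jv}, the Jost section satisfies
\begin{equation}\label{l2}
\int\|f\|^2dr\le\frac C{|\Im\zeta|},\qquad |c|^2\le1+|\gamma|\|f\|^2 .
\end{equation}
By \eqref{zs}, $\|v\|$ changes by a bounded factor on $r$-intervals of length $(1+|\zeta|)^{-1}$. The same holds for $v^\sharp$. So for large $n$, the matrix $M_n=[\omega^\perp,v]$ obeys
\begin{equation}\label{Mbound}
\|M_n(r,\zeta)\|^2\le C_r\Bigl(1+\frac{1+|\zeta|}{|\Im\zeta|}\Bigr),\qquad \zeta\in\C_\sigma .
\end{equation}

Let $T_n(r,\zeta)$ be the transport from $(0,0)$ to $(x,t_n)$. We use a fixed holomorphic frame at $(0,0)$ and the coordinates $(\Phi,c)$ at $(x,t_n)$. By Proposition \ref{transport}(c), its determinant converges to $d=C_0e^{i(\zeta r-\zeta^2)}$, with $C_0\neq0$.

By \eqref{rep}, \eqref{Mbound}, Lemma \ref{bdry} and (F3), the subharmonic function $\log^+\|T_n\|$ is bounded in $L^1$ on bounded subsets of $\C_\sigma$. Proposition \ref{transport}(a) gives $\|T_n(\bar\zeta)\|\le C\|T_n(\zeta)^{-1}\|$, so the same holds in the other half-plane. Hence $T_n$ is locally bounded, and it converges to a function $T(r,\zeta)$ that is entire in $\zeta$.

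The matrix $M_0(\lambda)$ converges to an invertible constant $M_0$, by the choice of $\xi_0$. Thus
\[
T=M\diag(d,1)M_0^{-1}\quad\text{on }\C_\sigma,\qquad M=\begin{pmatrix}\overline{c^\sharp}&\Phi\\-\gamma\overline{\Phi^\sharp}&c\end{pmatrix},\qquad\det M=a(\xi_0).
\]
The limits still satisfy \eqref{l2} and \eqref{Mbound}, with $|\Phi|$ in place of $\|f\|$.

\medskip\noindent\textbf{Step 3: an equation in $\zeta$.} Let $\Lambda=(\partial_\zeta T)T^{-1}$ and $H=MEM^{-1}$. On $\C_\sigma$,
\begin{equation}\label{Lam}
\Lambda=(\partial_\zeta M)M^{-1}+i(r-2\zeta)H .
\end{equation}
Proposition \ref{transport}(a) shows that $\|\Lambda(\bar\zeta)\|$ is comparable to $\|\Lambda(\zeta)\|$. By \eqref{Mbound} and (F4), the entire function $\Lambda$ is a polynomial in $\zeta$.

On the ray $\zeta=i\sigma N$, $N\to\infty$, we have $M=O(1)$ and $\partial_\zeta M=O(1/N)$. By \eqref{l2}, $H\to E$ in $L^1_{\rm loc}(dr)$ along this ray. Hence $\Lambda=-2i\zeta E+\Lambda_0(r)$.

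The off-diagonal entries of \eqref{Lam} now give $H_{12},H_{21}=O(1/N)$ on the ray. Since $H$ has rank one, $H_{22}=O(N^{-2})$. So $\Lambda_{22}=0$, and $\Lambda_{11}=\tr\Lambda=i(r-2\zeta)$.

Differentiating the limit of \eqref{zs} in $\zeta$ gives
\[
\partial_r\Lambda=iE+[i\zeta E+U,\Lambda].
\]
The terms of order $\zeta$ show that the off-diagonal part of $\Lambda_0$ is $-2U$. The terms of order one then give $q'=\frac{ir}2q$. Thus $q=q_0e^{ir^2/4}$.

\medskip\noindent\textbf{Step 4: the amplitude.} Set $r=0$ and $\varrho=|q_0|^2$. The limits of the Jost sections are the entire functions $Tv_0$ and $Tv_0^\sharp$. They solve
\[
\partial_\zeta\Phi=-2i\zeta\Phi-2iq_0c,\qquad \partial_\zeta c=-2i\gamma\bar q_0\Phi .
\]
For real $\zeta$, both have $\cJ$-square $j(\xi_0)$, and their $\cJ$-product is $a(\xi_0)$.

This system is Weber's equation. Its formal solutions are
\[
\zeta^{2i\gamma\varrho}\bigl(O(\zeta^{-1}),1\bigr)\qquad\text{and}\qquad e^{-i\zeta^2}\zeta^{-2i\gamma\varrho}\bigl(1,O(\zeta^{-1})\bigr),
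\]
and the second grows exponentially in the first and third quadrants. By \eqref{Mbound}, $v$ is the recessive solution in the one of these quadrants that lies in $\C_\sigma$. The asymptotics of parabolic cylinder functions \cite[\S12.9]{DLMF} give
\[
c=C\zeta^{2i\gamma\varrho}(1+o(1))\ \text{ in }\overline{\C_\sigma},\qquad \Phi\to0\ \text{ as }\zeta\to\sigma\infty,
\]
and $\Phi$ is bounded on $\R$. Hence $|c|^2\to j$ as $\zeta\to\sigma\infty$. Since $2\pi\gamma=\sigma$, it follows that $|c|\to\sqrt j\,e^{-\sigma\varrho}$ as $\zeta\to-\sigma\infty$.

In the same way, $\Phi^\sharp\to0$ and $|c^\sharp|^2\to j$ as $\zeta\to-\sigma\infty$. Evaluating $\cJ(v,v^\sharp)$ in this limit gives $|a(\xi_0)|=je^{-\sigma\varrho}$. For both values of $j$ in Lemma \ref{bdry}, this says $\varrho=-\log|a(\xi_0)|$. This is \eqref{goal}.
\end{proof}

\subsection{Completion of the proof}
\begin{proof}[Proof of Theorem \ref{main}]
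Convergence in measure is understood on bounded sets. Let $\varphi\in C_c^\infty$ be an even probability density, and $\varphi_t=2\sqrt t\,\varphi(2\sqrt t\,\cdot)$.

We have $\int W(t,\xi)d\xi=\pi\|u\|^2$, so $\{W(t,\cdot)>A\}$ has measure $O(1/A)$. By Proposition \ref{rad}, $\mathbf 1_{W\le A}\bigl(|\varphi_t*g_t|-\sqrt\rho\bigr)\to0$ almost everywhere, for each $A$. Therefore
\begin{equation}\label{meas}
|\varphi_t*g_t|\to\sqrt\rho\quad\text{in measure}.
\end{equation}

Let $\sigma=-1$. Since $\varphi_t*|g_t|^2\ge|\varphi_t*g_t|^2$, Fatou's lemma shows that every vague limit of $\fm_t[u(t)]=|g_t|^2d\xi$ dominates $\rho\,d\xi$. By Lemmas \ref{zeros} and \ref{bdry} and \eqref{trace}, the total masses agree. So $\fm_t[u(t)]\rightharpoonup\rho\,d\xi=\fm$. The limit has no atoms, so the mass of $u(t)$ on unit intervals tends to zero uniformly. With the $H^1$ bound this gives $\|u(t)\|_{L^\infty}\to0$. Thus Proposition \ref{sol} also holds for $\sigma=-1$, with $S=0$.

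Now let $\sigma=\pm1$. Then $\fm-\rho\,d\xi$ is a positive singular measure. We use the identity
\[
\iint\varphi_t(s)\varphi_t(s')|g_t(\xi+s)-g_t(\xi+s')|^2ds\,ds'=2\bigl(\varphi_t*|g_t|^2-|\varphi_t*g_t|^2\bigr)(\xi).
\]
Integrate it against $\theta\in C_c(\R)$, $\theta\ge0$, and put $\psi=\varphi*\varphi$. By \eqref{meas}, Fatou's lemma and the uniform continuity of $\theta$,
\[
\limsup_{t\to\infty}\iint\theta(\xi)\psi(r)\Bigl|g_t\Bigl(\xi+\frac r{2\sqrt t}\Bigr)-g_t(\xi)\Bigr|^2dr\,d\xi\le2\int\theta\,d(\fm-\rho\,d\xi).
\]
We may take $\theta=1$ on all but a small part of a given interval while making the right side arbitrarily small. Hence
\begin{equation}\label{slow}
g_t(\xi+r/2\sqrt t)-g_t(\xi)\to0\quad\text{in measure for }\psi(r)\,dr\,d\xi,
\end{equation}
and $g_t-\psi_t*g_t\to0$ in measure. Applying \eqref{meas} to $\psi$, we get $|g_t|\to\sqrt\rho$ in measure.

Define $G_t=\sqrt\rho\,g_t/|g_t|$, with the convention $0/0=1$, and $R(t)=e^{it\partial_x^2}\cF^{-1}G_t$. Then $G_t-g_t\to0$ in measure, so $G_t$ also satisfies \eqref{slow}. Since $|G_t|^2=\rho$ is a fixed integrable function, Vitali's theorem and Plancherel's identity give
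\[
2\int\Bigl(1-\widehat\varphi\Bigl(\frac x{2\sqrt t}\Bigr)^2\Bigr)|\cF^{-1}G_t|^2dx=\int\psi(r)\Bigl\|G_t\Bigl(\cdot+\frac r{2\sqrt t}\Bigr)-G_t\Bigr\|^2dr\to0 .
\]
Here $\widehat\varphi(x)=\int e^{-ixr}\varphi(r)dr$. The factor $1-\widehat\varphi^2$ is bounded below outside any neighborhood of zero. This proves (ii).

Finally, let $Z=u-S-R$, and let $s_t$ be obtained from $S(t)$ as $g_t$ is obtained from $u(t)$. The measures $|s_t|^2d\xi$ converge to the singular measure $\fm_{\rm sol}$, so $s_t\to0$ in measure. Thus $z_t=g_t-s_t-G_t$ is bounded in $L^2$ and tends to zero in measure. It follows that $z_tG_t\to0$ in $L^1$, and so
\[
|z_t|^2=|g_t-s_t|^2-\rho+o_{L^1}(1).
\]
By Proposition \ref{sol}, $|z_t|^2d\xi\rightharpoonup2\pi\nu_{\rm s}$. In view of \eqref{dollard}, this is (iii).
\end{proof}

\appendix
\section{Appendix}

\subsection{Operator identities}
\begin{proof}[Proof of Lemma \ref{ident}]
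Put $z=e^{y-x}$ and $z'=e^{y'-x}$. Then $p=\sqrt z/(1+z)$ and $\chi=1/(1+z)$. By residues, the kernels of $\Pi_h$ and $F$ are
\[
\frac i{2\pi}\frac z{z-z'+i0}\qquad\text{and}\qquad\frac i{2\pi}\frac{\sqrt{zz'}}{z-z'+i0}.
\]
So $p\Pi_h-Fp$ has kernel $\frac i{2\pi}p(y)\chi(y')$, and $[F,\chi]$ has kernel $\frac i{2\pi}p(y)p(y')$. Together with $pD=(D-\frac i2Y)p$ and $[D,Y]=-2ip^2$, this gives \eqref{id1} and \eqref{id2}.

Since $D-\frac i2Y$ annihilates the function $p$, we have $p\,m_h(D)=(D-\frac i2Y)Fp$. Also $(D-\frac i2Y)^2=D^2-iYD-\frac14$. These two facts give $pP=\Theta p$. Differentiating this identity in $x$, with $\partial_x\Theta=2p^2L$, gives $[Y,\Theta]=4p^2L$.

For the Lax equation, let $n=m_h(D)|u|^2$. Direct expansion gives
\begin{align*}
\partial_tL&=-i\sigma(u''F\bar u-uF\bar u'')-2iu(nF-F\bar n)\bar u,\\
[P_0,L]&=-i\sigma(u''F\bar u-uF\bar u'')-2uF(|u|^2)'F\bar u .
\end{align*}
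In Fourier variables, equality of the right sides follows from
\[
(\xi-\xi')F(\xi)F(\xi')=m_h(\xi-\xi')F(\xi')-m_h(\xi'-\xi)F(\xi).
\]
With $\alpha=e^{-2\pi\xi}$ and $\beta=e^{-2\pi\xi'}$, this is the identity
$\frac1{(1+\alpha)(1+\beta)}=\frac1{\beta-\alpha}\bigl(\frac\beta{1+\beta}-\frac\alpha{1+\alpha}\bigr)$.
\end{proof}

\subsection{The energy bound and the soliton}
\begin{proof}[Proof of Proposition \ref{gwp}]
By Proposition \ref{transport}, $a_u$ is conserved. By \eqref{adef}, \eqref{schur} and \eqref{trace}, so are $\|u\|$ and $\|L^+\phi\|=\|u+\lambda\phi\|$. Since $\lambda L^+\phi\to-L^+u$ as $\lambda\to i\sigma\infty$, the norm $\|L^+u\|$ is conserved. The kernel of $\Pi_h-\Pi$ is bounded, so $Du-\sigma u\Pi(|u|^2)$ is bounded in $L^2$.

Suppose that $\|\partial_xu(t_n)\|\to\infty$. Rescale, preserving the mass, to functions $u_n$ with $\|u_n'\|=1$. Then $Du_n-\sigma u_n\Pi(|u_n|^2)\to0$ in $L^2$. Hence $\|u_n\|_{L^6}$, and so $\|u_n\|_{L^\infty}$, is bounded below. After translation, $u_n$ has a weak limit $w\ne0$ with $Dw=\sigma w\Pi(|w|^2)$.

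The function $g=|w|^2$ satisfies $g'=i\sigma\bigl((\Pi g)^2-(\overline{\Pi g})^2\bigr)$. Therefore
\[
\xi\,\widehat g(\xi)=\frac\sigma{2\pi}\int_0^\xi\widehat g(s)\widehat g(\xi-s)\,ds,\qquad \xi>0 .
\]
Dividing by $\xi$ and letting $\xi\to0$ gives $\sigma\|w\|^2=2\pi$, which contradicts the hypothesis. So $u$ is bounded in $H^1$, and it is global by Theorem \ref{lwp}.
\end{proof}

\begin{lemma}\label{soliton}
Let $\sigma=1$, $w\in H^1$, and $a_w=(\lambda-\lambda_1)/(\lambda-\bar\lambda_1)$ with $\lambda_1=\xi_1+i\eta_1$. Then $\eta_1<\frac12$, and $w=e^{i\theta}Q_{\lambda_1}(\cdot-x_1)$ for some $\theta,x_1\in\R$.
\end{lemma}
\begin{proof}
By \eqref{trace}, $\gamma\|w\|^2=2\eta_1$. By \eqref{adef} and \eqref{schur},
\[
\ip\phi w=\frac{\|w\|^2}{\bar\lambda_1-\lambda},\qquad \|\phi\|=\frac{\|w\|}{|\bar\lambda_1-\lambda|}.
\]
Equality holds in the Cauchy--Schwarz inequality, so $L^+w=\bar\lambda_1w$.

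Let $\mu(x)=\ip{\chi w}w$. By \eqref{par}, $(pw,i\gamma\mu)$ is a parallel section of $\cE_{\bar\lambda_1}$. Integrating \eqref{Jx} gives $\mu'=2\eta_1\mu-\gamma\mu^2$. After a translation, $\gamma\mu=\eta_1(1+\tanh\eta_1x)$.

The bounded function $\Pi_h(|w|^2)$ is the boundary value of a function holomorphic in $0<\Im x<2\pi$, whose value at $x+i\pi$ is $i\gamma\mu(x)$. Hence
\[
\Pi_h(|w|^2)=i\eta_1\bigl(1+\tanh\eta_1(x-i\pi)\bigr),\qquad\eta_1<\tfrac12 .
\]
The eigenvalue equation becomes $w'=\bigl(i\xi_1-\eta_1\tanh\eta_1(x-i\pi)\bigr)w$. The mass fixes the modulus of the constant of integration.
\end{proof}

\subsection{Facts from function theory}
The first two facts follow from canonical factorization \cite[Ch.~II]{Gar}.
\begin{enumerate}
\item[(F1)] The zeros and the measure $\nu_g$ of a Schur function $g$ on $\C_+$ add under multiplication. If $g(iN)=1-\mu/N+O(N^{-2})$, then $\nu_g(\R)+2\sum\Im\lambda_j\le\mu$. Equality holds when the $\Im\lambda_j$ are bounded. If $|g|\ge e^{-C\eta}$ above an open interval, then $\nu_g$ vanishes on that interval.
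\item[(F2)] Let $\zeta=-1/(\lambda-\kappa)$, and let $g\not\equiv0$ be bounded and holomorphic on $\{\Im\zeta>N\}$. Its \emph{type} at $\kappa$ is the largest $\alpha\ge0$ such that $ge^{-i\alpha\zeta}$ is bounded. The type is additive under multiplication, and powers of $\zeta^{-1}$ have type zero. For a Schur function on $\C_+$ the type equals $\nu_g(\{\kappa\})$.
\item[(F3)] If $s\ge0$ is superharmonic on $\C_+$ and $\mathcal K\subset\C_+$ is bounded, then $\int_{\mathcal K}s\le C_{\mathcal K}\,s(i)$, for area measure. By the Riesz representation it suffices to check this for Green's functions, Poisson kernels and $\Im\lambda$, where it is elementary.
\item[(F4)] An entire function $g$ with $|g(\zeta)|\le C(1+|\zeta|)^m(1+|\Im\zeta|^{-m})$ is a polynomial. Indeed, the sub-mean inequality for $\log|g|$ on unit discs gives $|g|\le C(1+|\zeta|)^m$.
\end{enumerate}

\end{document}
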